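\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bK}{\mathbf{K}}

\begin{document}

\title[A power saving along non-integer prime powers]{A power saving in Szemer\'edi's theorem along non-integer prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c_1,\dots,c_k$ be distinct positive non-integers. We prove that, for some $\epsilon>0$ and all large $N$, every subset of $\{1,\dots,N\}$ with at least $N^{1-\epsilon}$ elements contains a configuration $x,x+[p^{c_1}],\dots,x+[p^{c_k}]$ with $p$ prime. This was known for sets of positive density. The proof combines the equidistribution of prime powers with an inverse theorem and an entropy argument.
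\end{abstract}

\maketitle

\section{Introduction}

The following theorem is due to S\'ark\"ozy \cite{Sa}.

\begin{Theorem}
Let $E\subset\{1,\dots,N\}$. If $E-E$ contains no non-zero square, or if it contains no number $p-1$ with $p$ prime, then $|E|=o(N)$.
\end{Theorem}

\begin{Remark}\mbox{}
\begin{enumerate}
\item In both cases one now has a \emph{power saving}, $|E|\ll N^{1-\epsilon}$. See Green \cite{Gr} for shifted primes and the preprint \cite{OA} for squares.
\item Much less is known for configurations with three or more points. For arithmetic progressions a power saving is false \cite{Beh}. For $x,x+P_1(y),\dots,x+P_k(y)$, where the $P_j\in\Z[y]$ have distinct degrees and vanish at $0$, the work of Peluse and Prendiville \cite{PP}, Peluse \cite{Pe}, and Shao and Wang \cite{SW} leads to a saving of a power of $\log N$. Versions with $y$ a shifted prime or a Piatetski-Shapiro number are given in \cite{KMTT} and \cite{Mo}.
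\end{enumerate}
\end{Remark}

From now on we fix non-integers $0<c_1<\dots<c_k$, and $p$ denotes a prime. Bergelson, Kolesnik, Madritsch, Son and Tichy proved that non-trivial linear combinations of the $p^{c_j}$ are uniformly distributed mod $1$, and deduced the following.

\begin{Theorem}[\cite{BKMST}, Corollary 3.2]
If $E\subset\Z^k$ has positive upper Banach density, then $([p^{c_1}],\dots,[p^{c_k}])\in E-E$ for some $p$.
\end{Theorem}

The point of their argument is that along these sequences zero is the only frequency that survives averaging. Unlike squares and shifted primes, they have no bias in residue classes. Frantzikinakis later used this equidistribution to prove a Szemer\'edi-type theorem. (See \cite{F1} for the earlier version along integers and \cite{KT} for extensions.)

\begin{Theorem}[\cite{F2}]\label{fra}
Every subset of $\mathbb N$ of positive upper density contains a configuration
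\begin{equation}\label{pattern}
x,\quad x+[p^{c_1}],\quad\dots,\quad x+[p^{c_k}].
\end{equation}
\end{Theorem}

The proof is ergodic, and leaves open how large a subset of $\{1,\dots,N\}$ must be in order to contain \eqref{pattern}. We show that a power saving holds for every $k$. Moreover, the number of configurations is at least a constant multiple of the number expected in a random set.

\begin{Theorem}[see Section 6]\label{main}
There are $\epsilon,c,N_0>0$, depending only on $c_1,\dots,c_k$, with the following property. If $N\ge N_0$ and $E\subset\{1,\dots,N\}$ has density $\delta=|E|/N\ge N^{-\epsilon}$, then
\[
\sum_{N^{1/(4c_k)}<p\le N^{1/c_k}}\frac{\log p}{p}\,
\bigl|E\cap(E-[p^{c_1}])\cap\dots\cap(E-[p^{c_k}])\bigr|\ \ge\ c\,\delta^{k+1}N\log N .
\]
In particular, $E$ contains a configuration \eqref{pattern} with $k+1$ distinct points.
\end{Theorem}

In ergodic terms, this is a polynomial bound for the time of a large multiple return.

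\begin{Corollary}[see Section 6]\label{rec}
There is $C=C(c_1,\dots,c_k)$ such that for every invertible probability preserving system $(X,\mathcal B,\mu,T)$ and every $A\in\mathcal B$ with $\mu(A)>0$, some prime $p\le C\mu(A)^{-C}$ satisfies
\[
\mu\bigl(A\cap T^{-[p^{c_1}]}A\cap\dots\cap T^{-[p^{c_k}]}A\bigr)\ge C^{-1}\mu(A)^{k+1}.
\]
\end{Corollary}

\begin{Remark}\mbox{}
\begin{enumerate}
\item If $c_k>1$, the greedy algorithm gives a set of size $\gg N^{1-1/c_k}$ with no difference $[p^{c_k}]$. So the bound has the right shape. We do not compute $\epsilon$.
\item It matters that the exponents are distinct. By \cite{Beh}, there is no power saving for $x,x+[p^c],x+2[p^c]$.
\item For $k\ge2$ we have not found a power saving in the literature even when $p$ is replaced by an arbitrary integer. Our proof does not cover integer exponents.
\item Only the size of $E$ is used. Thus Theorem \ref{main} applies to dense subsets of the primes, and to the integers that omit a given digit in a large enough base.
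\end{enumerate}
\end{Remark}

Section 2 contains a version of the exponential sum estimate of \cite{BKMST} that is uniform in the coefficients, proved by their method. In Section 4 we extend the principle that only the zero frequency survives to the configuration \eqref{pattern}. For $p\asymp P$, we may replace $1_E(x+[p^{c_j}])$ by the density of $E$ on an interval of length $P^{c_j-\eta}$, with a power saving in the error. This uses Bergelson's PET induction \cite{Be}, a theorem of Kravitz, Kuca and Leng \cite{KKL}, and the degree lowering of Peluse and Prendiville \cite{PP,Pe}. The passage from small to large scales is modelled on the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}. An analogue for integer polynomials is the multilinear Weyl inequality of \cite{KMPWW}.

It remains to find $P$ for which the smoothed count is large. Pigeonholing an $L^2$ energy, as in Bourgain's nonlinear Roth theorem \cite{Bo}, takes $\delta^{-O(1)}$ dyadic scales, and we have only $O(\log(1/\delta))$. In Section 5 we use entropy to find scales at which $E$ resembles a set of dimension close to $1$. This borrows from the local entropy averages of Hochman and Shmerkin \cite{HS} and from the nearly uniform Frostman measures of Kuca, Orponen and Sahlsten \cite{KOS}. (See \cite{Zh,CLS} for three-point configurations in fractal sets.) The difficulty is that $x$ lies in the sparse set $E$, so estimates that hold for most $x\le N$ say nothing about it. We deal with this by resampling $k$ disjoint blocks of binary digits of $x$. This leads to the triangular averages of Section 3, which we estimate by a $TT^*$ argument in the manner of Stein and Wainger \cite{StW}.

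\section{Equidistribution}

Put $c_0=0$, $\Gamma_j(t)=(t^{c_1},\dots,t^{c_j})$ and $\Gamma=\Gamma_k$. In this section we prove the following variant of \cite[Proposition 2.1]{BKMST}.

\begin{Theorem}\label{primes}
Let $0<a<b$. There is $\kappa>0$ such that for $P\ge2$, every interval $I\subset(P,2P]$ and every $\xi\in\R^k$ with $P^a\le|\xi|\le P^b$,
\[
\sum_{p\in I}e\bigl(\xi\cdot\Gamma(p/P)\bigr)\log p\ll P^{1-\kappa}.
\]
\end{Theorem}

Our conventions are as follows.
\begin{enumerate}
\item $e(x)=\exp(2\pi ix)$, $\T=\R/\Z$, $|\xi|=\max_j|\xi_j|$, and $\cC$ is complex conjugation.
\item $\E$ denotes a normalized sum or integral. All functions are measurable, and $f$ is \emph{$1$-bounded} if $|f|\le1$.
\item Implied constants may depend on $c_1,\dots,c_k$ and on other fixed parameters, such as $a$ and $b$ above.
\end{enumerate}

We begin with two standard estimates.

\begin{Lemma}\label{osc}
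Let $I,H$ be compact intervals, and let $\phi=(\phi_1,\dots,\phi_r)$ be real analytic near $I\times H$. Assume that for each $h\in H$ the functions $1,\phi_1(\cdot,h),\dots,\phi_r(\cdot,h)$ are linearly independent on $I$. Then there is $c>0$ such that, uniformly in $h\in H$, $\xi\neq0$, $\epsilon>0$ and intervals $J\subset I$,
\[
\int_Je(\xi\cdot\phi(u,h))\,du\ll|\xi|^{-c},\qquad
\bigl|\{u\in I:|\xi\cdot\partial_u\phi(u,h)|\le\epsilon|\xi|\}\bigr|\ll\epsilon^c .
\]
\end{Lemma}

\begin{proof}
At every $(u,h,\xi/|\xi|)$, some $u$-derivative of $\xi\cdot\phi$ of positive order is non-zero. By compactness, $I$ splits into $O(1)$ intervals on each of which one derivative of bounded positive order has size $\gg|\xi|$. All derivatives of bounded order are $O(|\xi|)$. Now apply van der Corput's lemma \cite[Chapter VIII]{St} and its sublevel set version.
\end{proof}

\begin{Lemma}[{\cite[Theorems 5.9, 5.11, 5.13]{Ti}}]\label{vdc}
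Let $r\ge2$, $K=2^{r-1}$ and $X\ge1$. If $\Phi$ is real and smooth, and $0<\lambda\le|\Phi^{(r)}|\le h\lambda$ on an interval $I$ of length at most $X$, then
\[
\sum_{n\in I}e(\Phi(n))\ll 1+h^{2/K}X\lambda^{1/(2K-2)}+X^{1-2/K}\lambda^{-1/(2K-2)} .
\]
\end{Lemma}

\begin{Proposition}\label{integers}
Let $0<a<b$. There is $\kappa>0$ such that
\[
\sum_{n\in I}e\bigl(\xi\cdot\Gamma(n/X)\bigr)\ll X^{1-\kappa}
\]
whenever $X\ge1$, $I\subset(X,2X]$ is an interval and $X^a\le|\xi|\le X^b$.
\end{Proposition}

\begin{proof}
If $|\xi|\le X^{1/2}$, the sum differs from the corresponding integral by $O(X^{1/2})$, and Lemma \ref{osc} applies. Otherwise choose $r\ge2$ with $X^{r-3/2}<|\xi|\le X^{r-1/2}$. Since no $c_j$ is an integer, Lemma \ref{osc} applies to $\Gamma^{(r-1)}$. Hence $|\xi\cdot\Gamma^{(r)}|\ge X^{-\epsilon}|\xi|$ on $[1,2]$ outside a set of measure $O(X^{-c\epsilon})$. This set consists of $O(1)$ intervals, because a non-zero combination of $k$ real powers has fewer than $k$ positive zeros. On each remaining interval, Lemma \ref{vdc} gives the bound
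\[
O\bigl(X^{1+\epsilon-1/(4K-4)}+X^{1-2/K+(3/2+\epsilon)/(2K-2)}\bigr).
\]
Both exponents are less than $1$ if $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
We include higher prime powers, at a negligible cost, and apply Vaughan's identity \cite[Section 13.4]{IK} with both parameters equal to $P^{1/3}$. After partial summation and a dyadic decomposition, it suffices to save a power of $P$ in the sums
\[
S_1=\sum_{u\le P^{2/3}}\Bigl|\sum_{uv\in I'}e(\xi\cdot\Gamma(uv/P))\Bigr|,\qquad
S_2=\sum_{Y<u\le2Y}\Bigl|\sum_{uv\in I'}\beta_v\,e(\xi\cdot\Gamma(uv/P))\Bigr| .
\]
Here $I'\subset I$ is an interval, $|\beta_v|\le1$ and $P^{1/3}\ll Y\ll P^{2/3}$. For $S_1$ use Proposition \ref{integers} with $X=P/u$. For $S_2$, the Cauchy--Schwarz inequality gives
\[
S_2^2\ll Y\sum_{v,v'\asymp P/Y}\Bigl|\sum_{u\in I_{v,v'}}e(\xi'\cdot\Gamma(u/Y))\Bigr|,\qquad
\xi'_j=\xi_j\,(Y/P)^{c_j}\bigl(v^{c_j}-(v')^{c_j}\bigr),
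\]
with intervals $I_{v,v'}\subset(Y,2Y]$. We have $|\xi'|\asymp|\xi|\,|v-v'|\,Y/P$. The pairs with $|v-v'|\le P^{1-a/2}/Y$ form a proportion $O(P^{-a/2}+P^{-1/3})$ of all pairs, and Proposition \ref{integers} applies to the others.
\end{proof}

\section{Triangular averages}

Fix $0<\rho_0\le1$. We estimate averages in which the $j$-th function does not depend on the first $j-1$ variables.

\begin{Theorem}\label{tri}
There is $\gamma\in(0,1]$ with the following property. Let $\rho_1,\dots,\rho_k\in[\rho_0,1]$ and $m\ge1$. For $1\le j\le k$ let $\phi_j(u;z_{j+1},\dots,z_k)$ be $1$-bounded and vanish for $u\notin[0,1]$. Suppose that one of these functions, $\phi_{j_0}$, always has integral zero in $u$ over each dyadic interval of length $2^{1-m}$. Then
\[
\int_{[0,1]^k}\Bigl|\int_1^2\prod_{j=1}^k\phi_j(z_j+\rho_jt^{c_j};z_{j+1},\dots,z_k)\,dt\Bigr|\,dz\ll2^{-\gamma m}.
\]
\end{Theorem}

We remove the functions one at a time, by means of the next lemma.

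\begin{Lemma}\label{single}
Let $1\le j\le k$, $\rho\in[\rho_0,1]$, $0<\delta\le1/2$ and $\Xi\subset\R^{j-1}$. For $1$-bounded functions $W$ and $g$ put
\[
T_\xi(x)=\int_1^2W(t)\,e(\xi\cdot\Gamma_{j-1}(t))\,g(x+\rho t^{c_j})\,dt .
\]
If $\sup_{\xi\in\Xi}|T_\xi|>\delta$ on a set $Z\subset[0,1]$ of measure at least $\delta$, then $\|T_\xi\|_{L^2[0,1]}\ge\delta^{O(1)}$ for some $\xi\in\Xi$.
\end{Lemma}

\begin{proof}
We may assume $j\ge2$. Substitute $u=\rho t^{c_j}$, absorb the Jacobian into $W$, and rescale the coordinates of $\xi$. Then
\[
T_\xi(x)=\int_IW(u)\,e(\xi\cdot\phi(u))\,g(x+u)\,du,\qquad \phi(u)=(u^{\theta_i})_{1\le i<j},
\]
where $\theta_i=c_i/c_j\in(0,1)$, $W=O(1)$ and $I\subset[\rho_0,2^{c_j}]$.

The function $(\phi(u+h)-\phi(u))/h$ extends analytically to $h=0$. For every $h\in[0,1]$, its components, those of $\phi$, and $1$ are linearly independent. For $h=0$ this holds because the exponents $0,\theta_i,\theta_i-1$ are distinct. For $h>0$ it holds because $\phi(u+h)$ is smooth at $u=0$, while no non-zero combination of the $u^{\theta_i}$ is. So Lemma \ref{osc} gives
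\begin{equation}\label{orth}
\int_{I\cap(I-h)}e\bigl(\xi\cdot\phi(u)-\xi'\cdot\phi(u+h)\bigr)\,du\ll\bigl(h(|\xi|+|\xi'|)\bigr)^{-c}.
\end{equation}

For $x\in Z$ choose $\xi(x)$ measurably, from a countable dense subset of $\Xi$, so that $|T_{\xi(x)}(x)|>\delta$. Integrate over $Z$ and remove $g$ by the Cauchy--Schwarz inequality in the variable $x+u$. This gives
\[
\int_0^1\!\!\int_{Z\cap(Z+h)}\Bigl|\int_{I\cap(I-h)}\!\!V_h(u)\,e\bigl(\xi(x)\cdot\phi(u)-\xi(x-h)\cdot\phi(u+h)\bigr)du\Bigr|\,dx\,dh\gg\delta^4,
\]
where $V_h(u)=W(u)\overline{W(u+h)}$. Fix $h\gg\delta^4$ such that the innermost integral has size $\gg\delta^4$ on a set $Z'\subset Z$ of measure $\gg\delta^4$.

Suppose that $R$ of the points $(\xi(x),\xi(x-h))$, $x\in Z'$, are $\delta^{-C}$-separated. All the corresponding exponentials correlate with the one function $V_h$. By the Cauchy--Schwarz inequality and \eqref{orth}, $R^2\delta^8\ll R+R^2\delta^{c(C-4)}$. For a large constant $C$ this forces $R\ll\delta^{-8}$. Thus $\xi(Z')$ is covered by $O(\delta^{-8})$ balls of radius $\delta^{-C}$, and hence by $\delta^{-O(1)}$ balls whose radius is a small multiple of $\delta$. One of these contains $\xi(x)$ for a set of $x\in Z'$ of measure $\delta^{O(1)}$. Any one of these values $\xi$ satisfies $|T_\xi|\ge\delta/2$ on that set.
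\end{proof}

\begin{proof}[Proof of Theorem \ref{tri}]
Denote the left side by $2\delta$ and assume $\delta>0$. Let $W_j(t)$ be the product of the factors with index greater than $j$. It depends only on $t$ and $z_{j+1},\dots,z_k$. We claim that for $0\le j\le k$ there is $\delta_j\ge\delta^{O(1)}$ such that
\[
\sup_{\xi\in\Xi_j}\Bigl|\int_1^2W_j(t)\,e(\xi\cdot\Gamma_j(t))\,dt\Bigr|>\delta_j
\]
on a set of $(z_{j+1},\dots,z_k)$ of measure at least $\delta_j$. Here $\Xi_j=\R^j$ for $j<j_0$, and $\Xi_j=\{\xi\in\R^j:|\xi|\ge\delta_{j_0}2^m\}$ for $j\ge j_0$.

For $j=0$ this is clear. Assume it for $j-1$. By Fubini's theorem, for a set of $(z_{j+1},\dots,z_k)$ of measure $\delta^{O(1)}$ we can apply Lemma \ref{single} with $x=z_j$, $W=W_j$ and $g=\phi_j$. With Plancherel's theorem, it yields $\xi\in\Xi_{j-1}$ such that
\[
\int_\R|\widehat{\phi_j}(\zeta)|^2\,\Bigl|\int_1^2W_j(t)\,e\bigl(\xi\cdot\Gamma_{j-1}(t)+\zeta\rho_jt^{c_j}\bigr)\,dt\Bigr|^2d\zeta\ge\delta^{O(1)}.
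\]
So the inner integral has size at least $\delta^{O(1)}$ for some $\zeta$. If $j=j_0$, then $\phi_j$ has a primitive supported in $[0,1]$ and bounded by $2^{1-m}$. Hence $\int_{|\zeta|\le R}|\widehat{\phi_j}|^2\ll(R2^{-m})^2$ for all $R>0$, and we may take $|\zeta|\ge\delta^{O(1)}2^m$. This proves the claim.

Since $W_k=1$, the case $j=k$ and Lemma \ref{osc} give $2^m\le\delta^{-O(1)}$.
\end{proof}

\section{An inverse theorem along non-integer powers}

In this section $P$ runs through a sequence tending to infinity, and all data may depend on $P$. We write $\E_n$ for the average over integers $P<n\le2P$. A function on $\R$ is \emph{admissible} if it is $1$-bounded and has Lipschitz constant $O(1)$. A quantity is \emph{large} if its modulus is at least $P^{-o(1)}$. Errors $O(P^{-c})$, with $c>0$ fixed, do not affect largeness.

An implication between largeness statements that holds for all sequences of data is automatically uniform over families of data. To see this, choose a nearly worst member of the family for each $P$. We use this without comment.

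\begin{Theorem}\label{inv}
Let $w$ be $1$-bounded, let $f_1,\dots,f_k$ be admissible, and let $\vartheta$ be a complex measure on $[-P^{c_k},P^{c_k}]$ of total variation at most $1$. Suppose that
\begin{equation}\label{hyp}
\E_{x\in[0,P^{c_k}]}\Bigl|\E_n\,w(n)\,(f_k*\vartheta)(x+n^{c_k})\prod_{1\le j<k}f_j(x+n^{c_j})\Bigr|
\end{equation}
is large. Then there is $\xi\in\R^k$ with $|\xi|\le P^{c_k+1}$ such that both $\E_n\,w(n)e(\xi\cdot\Gamma(n/P))$ and $\widehat\vartheta(\xi_kP^{-c_k})$ are large.
\end{Theorem}

We use induction on $k$. Until the proof is complete, we assume the theorem for $c_1,\dots,c_{k-1}$, with $\vartheta$ the unit mass at $0$. For $k=1$ this assumption is a tautology.

Put $C_0=2^{c_k}+5$ and $X=C_0P^{c_k}$. We identify $X$-periodic functions with functions on $\T$ by rescaling. So a function on $\T$ is admissible if it is $1$-bounded and $O(P^{c_k})$-Lipschitz. Put $\gamma_0=0$ and $\gamma_j(n)=n^{c_j}/X$ for $j\ge1$. For functions on $\T$ define
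\[
\cL(f_0,\dots,f_{k-1};g)=\E_n\int_\T g(x+\gamma_k(n))\prod_{0\le j<k}f_j(x+\gamma_j(n))\,dx .
\]
An average over $\T$ is an average of averages over intervals of length $P^{c_{k-1}}/X$. So the induction hypothesis also applies when $x$ is averaged over $\T$.

We recall the box norms. Let $\bK=(K_1,\dots,K_s)$, $s\ge1$, be a list of intervals or finite sets. For $h,h'\in\prod_iK_i$ and $\omega\in\{0,1\}^s$, let $h^\omega$ have coordinates $h_i$ where $\omega_i=0$ and $h_i'$ where $\omega_i=1$. Write $\Sigma h=h_1+\dots+h_s$ and
\[
\Delta_{h,h'}f(y)=\prod_\omega\cC^{|\omega|}f(y+\Sigma h^\omega),\qquad
\|f\|_\bK^{2^s}=\E_{h,h'}\int_\T\Delta_{h,h'}f .
\]
We write $H^t$ for $t$ copies of $H$ in a list. The list $[0,1]^s$ gives the Gowers norm $U^s(\T)$. A \emph{cylinder function} of $h$ is a product of $1$-bounded functions, each independent of at least one $h_i$. It may also depend on other variables. For a cylinder function $b$, repeated use of the Cauchy--Schwarz inequality gives
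\begin{equation}\label{box}
|\E_h\Phi(h)b(h)|^{2^s}\le\E_{h,h'}\prod_\omega\cC^{|\omega|}\Phi(h^\omega).
\end{equation}
If $S_Hf=\E_{u\in H}f(\cdot+u)$, then
\begin{equation}\label{ind}
\|f\|_{H,\bK}^{2^{s+1}}=\E_{h,h'}\|S_H\Delta_{h,h'}f\|_2^2 .
\end{equation}
For intervals $H,H'$ and $1$-bounded $f$ we have $\|S_Hf\|_2\le\|S_{H'}f\|_2+O(|H'|/|H|)$. Hence a large box norm stays large when one of its intervals is shortened by a power of $P$.

We need the following special case of a theorem of Kravitz, Kuca and Leng. Box norms on $\Z^D$ are defined as above, with a sum in place of the integral.

\begin{Lemma}[{\cite[Theorem 1.6]{KKL}}]\label{kkl}
Given $d,\ell,D$, there are $t$ and $C$ such that the following holds. Let $Q_1,\dots,Q_\ell$ be polynomials of degree $d$ with coefficients in $\{0,1\}^D$ and distinct leading coefficients $v_1,\dots,v_\ell$. Let $Z,U\in\mathbb N$ satisfy $C\delta^{-C}\le Z\le U^{1/d}$, and let $g_0,\dots,g_\ell$ be $1$-bounded and supported on $\{1,\dots,U\}^D$. If
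\[
\Bigl|\sum_{y\in\Z^D}\E_{1\le z\le Z}\,g_0(y)\prod_{i=1}^\ell g_i(y+Q_i(z))\Bigr|\ge\delta U^D,
\]
then $\|g_0\|_\bK^{2^{\ell t}}\ge C^{-1}\delta^CU^D$, where $\bK$ lists each progression $v_i\cdot\{-Z^d,\dots,Z^d\}$ exactly $t$ times.
\end{Lemma}

Let $\kappa_0$ be given by Proposition \ref{integers} with $a=1/2$ and $b=c_k+1$. Put
\[
\tau=\tfrac1{10}\min(1,\kappa_0,c_k-c_{k-1}),\qquad H_3=[0,1],\qquad H_l=[0,P^{-l\tau}]\quad(l\ge4).
\]
If $g$ is smooth at one of these scales, then $\cL$ is controlled by a box norm of $g$ at the next larger scale.

\begin{Proposition}\label{control}
For each fixed $l\ge4$ there is $t\ge1$ with the following property. Let $f_0,\dots,f_{k-1}$ be admissible, and let $g$ be $1$-bounded and $O(P^{l\tau})$-Lipschitz on $\T$. If $\cL(f_0,\dots,f_{k-1};g)$ is large, then so is $\|g\|_{H_{l-1}^t}$.
\end{Proposition}

\begin{proof}
\emph{Case I: $l=4$.} A shift by $x'\in[0,P^{c_{k-1}}/X]$ changes $g$ by $O(P^{-6\tau})$. Therefore
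\[
\int_\T\E_{x'}\Bigl|\E_n\,g(x+\gamma_k(n))\prod_{1\le j<k}f_j(x+x'+\gamma_j(n))\Bigr|\,dx
\]
is large. Apply the induction hypothesis with $w(n)=g(x+\gamma_k(n))$. For a set of $x$ of large measure we obtain $\xi\in\R^{k-1}$, $|\xi|\le P^{c_k+1}$, such that
\[
\E_n\,g(x+\gamma_k(n))\,e(\xi\cdot\Gamma_{k-1}(n/P))
\]
is large. If $|\xi|\ge P^{1/2}$, partial summation and Proposition \ref{integers} bound this by $O(P^{4\tau-\kappa_0})$. So $|\xi|<P^{1/2}$, and the average differs from the corresponding integral by $O(P^{-1/2})$. Lemma \ref{single}, with $j=k$, $W=1$ and $\rho=1/C_0$, now gives one $\xi$ for which $\|T_\xi\|_{L^2[0,1]}$ is large. By Parseval's identity and Lemma \ref{osc}, $\sum_{\zeta\in\Z}|\widehat g(\zeta)|^2(1+|\zeta|)^{-c}$ is large. Hence some $\widehat g(\zeta)$ is large, and so is $\|g\|_{U^2(\T)}$.

\emph{Case II: $l\ge5$.} We first remove the $f_j$, which may be much less smooth than $g$. Let $M=[P^{1-\tau}]$, and choose $n_0\in[P,2P]$ such that the average defining $\cL$ is large when restricted to $n=n_0+m$, $1\le m\le M$. For $j<k$, replace $\gamma_j(n_0+m)$ by its Taylor polynomial $q_j(m)$ of a fixed order greater than $(c_k+1)/\tau$. This costs $O(1/P)$. For fixed $i\ge0$ and $m=O(M)$ we have
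\begin{equation}\label{small}
q_j^{(i)}(m)\ll P^{c_{k-1}-c_k-i}\le P^{-10\tau-i}.
\end{equation}

Our average has the form
\[
\frac1M\sum_{m\in I}\int_\T\Psi(x,m)\prod_{q\in\mathcal Q}f_q(x+q(m))\,dx,
\]
where $I\subset[1,M]$ is an interval, $\mathcal Q$ is a list of polynomials, the $f_q$ are $1$-bounded, and $\Psi$ collects the copies of $g$. Choose $q_*\in\mathcal Q$, replace $x$ by $x-q_*(m)$, and apply the Cauchy--Schwarz inequality in $x$. This removes the factors for which $q-q_*$ is constant. It bounds the squared modulus by $O(1)$ times an average, over $|h|<M$, of expressions of the same form. In these, $I$ becomes $I\cap(I-h)$, the function $\Psi$ becomes
\[
\Psi(x-q_*(m),m)\,\overline{\Psi(x-q_*(m+h),m+h)},
\]
and the new list consists of the non-constant polynomials $(q-q_*)(m)$ and $(q-q_*)(m+h)$.

Take $q_*=q_0=0$ at the first step, and a member of least degree at each later step. Record, from the highest degree down, the number of distinct leading coefficients in each degree. This vector decreases lexicographically at each later step, so the list is empty after some number $r$ of steps. We run the procedure with the shifts $h$ and the coefficients of $q_1,\dots,q_{k-1}$ as indeterminates, so that $r$ does not depend on their values.

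It follows that for a large proportion of $h\in(-M,M)^r\cap\Z^r$ the quantity
\begin{equation}\label{onlyg}
\frac1M\sum_{m\in I_h}\int_\T\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}g(x+A_\omega(m))\,dx
\end{equation}
is large. Here $I_h\subset[1,M]$ is an interval and, after one more translation of $x$, we have $A_0=0$ and
\[
A_\omega(m)=\gamma_k(n_0+m+\omega\cdot h)-\gamma_k(n_0+m)+q_{\omega,h}(m).
\]
Each $q_{\omega,h}$ is a sum of $O(1)$ terms $\pm q_j(m+\omega'\cdot h)$. We can fix such an $h$ with $|\omega\cdot h|/M$ large for all $\omega\ne0$. Since $c_k\notin\Z$, we have $|\gamma_k^{(i)}|\asymp P^{-i}$ on $[P/2,4P]$ for every fixed $i$. With \eqref{small}, this gives
\[
|A_\omega^{(i)}(m)|=P^{-i-\tau+o(1)}\qquad(\omega\ne0,\ i\ge1\text{ fixed},\ 0\le m\le M).
\]

Put $\alpha=l\tau$. Let $d\ge1$ be the least integer with $\beta:=(\alpha-\tau)/(d+\frac12)<\frac12$. Then $\beta>2\tau$, because $\beta\ge8\tau/3$ if $d=1$ and $\beta\ge3/10$ otherwise. Let $Z=[P^{1-\beta}]$. The average \eqref{onlyg} is large on some subinterval $m=m'+z$, $1\le z\le Z$. On it,
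\[
A_\omega(m'+z)=\sum_{i=0}^da_{\omega,i}z^i+O\bigl(P^{-\alpha-\beta/2+o(1)}\bigr),
\]
and the error can be dropped since $g$ is $O(P^\alpha)$-Lipschitz.

Let $\Z^D$ have the basis $e_{\omega,i}$, where $\omega\ne0$ and $1\le i\le d$. Let $\pi:\Z^D\to\R$ be the homomorphism with $\pi(e_{\omega,i})=a_{\omega,i}$. Put $Q_\omega(z)=\sum_iz^ie_{\omega,i}$. For $x\in\T$ consider the functions $y\mapsto\cC^{|\omega|}g(x+a_{\omega,0}+\pi(y))$, restricted to $\{1,\dots,U\}^D$. When $U$ is big enough, they satisfy the hypothesis of Lemma \ref{kkl}, with a large $\delta$ independent of $U$, for a set of $x$ of measure at least $\delta$. Integrate the conclusion over $x$ and let $U\to\infty$. We find that $g$ has a large box norm along a bounded number of copies of the progressions $a_{\omega,d}\cdot\{-Z^d,\dots,Z^d\}$.

These progressions have steps $P^{-d-\tau+o(1)}$, and $d+\tau>\alpha$. So they can be replaced by the intervals that they span. These have length $P^{-\alpha+\beta/2+o(1)}$, which exceeds $|H_{l-1}|=P^{-\alpha+\tau}$ by a power of $P$. Shortening them finishes the proof.
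\end{proof}

By a \emph{dual function} we mean a function on $\T$ of the form
\begin{equation}\label{dual}
F(y)=\int\E_n\,w(n)\prod_{0\le j<k}f_j\bigl(y+u+\gamma_j(n)-\gamma_k(n)\bigr)\,d\vartheta(u),
\end{equation}
where the $f_j$ are admissible, $|w|\le1$, and $\vartheta$ has total variation at most $1$. Such an $F$ is admissible. In the next three lemmas $F$ is given by \eqref{dual} and $s\ge1$ is fixed. The first lemma is the dual-difference interchange of \cite{PP,Pe}.

\begin{Lemma}\label{swap}
Let $\bK$ have length $s$, fix $h''$, and put $D_h=\Delta_{h,h''}F$. Let $g_h$ be $1$-bounded functions, and put $g_{h,h'}=\prod_\omega\cC^{|\omega|}g_{h^\omega}$. If $\E_h\int_\T D_hg_h$ is large, then for some $u$ so is
\[
\E_{h,h'}\bigl|\cL\bigl(\Delta_{h,h'}f_0,\dots,\Delta_{h,h'}f_{k-1};\,g_{h,h'}(\cdot-u)\bigr)\bigr| .
\]
\end{Lemma}

\begin{proof}
We have $D_h(y)=F(y+\Sigma h)\,b(y,h)$, where $b$ is a cylinder function of $h$. Expand this one factor $F$ by \eqref{dual}. For fixed $y,u,n$, bound $|w(n)|$ by $1$ and apply \eqref{box} with
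\[
\Phi(h)=g_h(y)\prod_{0\le j<k}f_j\bigl(y+\Sigma h+u+\gamma_j(n)-\gamma_k(n)\bigr).
\]
Then use H\"older's inequality, and substitute $y+u=x+\gamma_k(n)$.
\end{proof}

\begin{Lemma}\label{grow}
Let $l$ and $t$ be as in Proposition \ref{control}, and let $\bK$ have length $s$. If $\|F\|_{H_l,\bK}$ is large, then so is $\|F\|_{H_{l-1}^t,\bK}$.
\end{Lemma}

\begin{proof}
By \eqref{ind}, we can fix $h''$ so that $\E_h\|S_{H_l}D_h\|_2^2$ is large. This equals $\E_h\int D_hg_h$, where
\[
g_h(y)=\E_{u,u'\in H_l}\overline{D_h(y+u-u')} .
\]
The $g_h$, and hence the $g_{h,h'}$, are $1$-bounded and $O(P^{l\tau})$-Lipschitz. By Lemma \ref{swap} and Proposition \ref{control}, the quantity
\[
\E_{h,h'}\|g_{h,h'}\|_{H_{l-1}^t}^{2^t}
=\E_{v,v'\in H_{l-1}^t}\int_\T\E_{h,h'}\prod_\omega\cC^{|\omega|}\Delta_{v,v'}g_{h^\omega}(y)\,dy
\]
is large. Fix $h'$ so that it remains large. The factors with $\omega\ne0$ form a cylinder function of $h$. The remaining factor $\Delta_{v,v'}g_h$ is an average, over shifts $\mathbf u=(u_\sigma)_{\sigma\in\{0,1\}^t}$, of the functions $\overline{\Delta_{h,h''}F_{v,v',\mathbf u}}$, where
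\[
F_{v,v',\mathbf u}(y)=\prod_{\sigma\in\{0,1\}^t}\cC^{|\sigma|}F(y+\Sigma v^\sigma+u_\sigma).
\]
Now $\Delta_{h,h''}F_{v,v',\mathbf u}(y)$ is $F_{v,v',\mathbf u}(y+\Sigma h)$ times a cylinder function of $h$. By \eqref{box} and H\"older's inequality, $\E_{v,v'}\|F_{v,v',\mathbf u}\|_\bK^{2^s}$ is large for some $\mathbf u$. This is a box inner product of $2^{s+t}$ translates of $F$. By the Gowers--Cauchy--Schwarz inequality, it is at most $\|F\|_{H_{l-1}^t,\bK}^{2^{s+t}}$.
\end{proof}

\begin{Lemma}\label{lower}
If $\|F\|_{U^{s+2}(\T)}$ is large, then so is $\|F\|_{U^{s+1}(\T)}$.
\end{Lemma}

\begin{proof}
Put $D_h=\Delta_{h,0}F$ for $h\in[0,1]^s$, so that $\E_h\|D_h\|_{U^2}^4$ is large. There are a set $\Omega$ of large measure and a function $\psi:[0,1]^s\to\Z$, zero outside $\Omega$, such that $\widehat{D_h}(\psi(h))$ is uniformly large on $\Omega$. As $D_h$ is admissible, $|\psi|\le P^{c_k+o(1)}$.

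Apply Lemma \ref{swap} with $g_h(y)=1_\Omega(h)\lambda_he(-\psi(h)y)$, for suitable $\lambda_h$ of modulus $1$. Put $\zeta=\sum_\omega(-1)^{|\omega|}\psi(h^\omega)$. For a set of $(h,h')$ of large measure, all the $h^\omega$ lie in $\Omega$ and
\[
\int_\T\Bigl|\E_n\,e(-\zeta\gamma_k(n))\prod_{1\le j<k}\Delta_{h,h'}f_j(x+\gamma_j(n))\Bigr|\,dx
\]
is large. By the induction hypothesis, $\E_n\,e(\xi\cdot\Gamma(n/P))$ is large for some $\xi$ with $|\xi|\le P^{c_k+1}$ and $\xi_k=-\zeta/C_0$. Proposition \ref{integers} forces $|\zeta|\le P^{o(1)}$.

We can therefore fix $\zeta$ and $h'$ so that, on a subset of $\Omega$ of large measure, $\psi$ agrees with
\[
\psi'(h)=\zeta-\sum_{\omega\ne0}(-1)^{|\omega|}\psi(h^\omega).
\]
Hence
\[
\E_h|\widehat{D_h}(\psi'(h))|^2=\int_\T\E_h\int_\T D_h(y+z)\,\overline{D_h(y)}\,e(-\psi'(h)z)\,dz\,dy
\]
is large. The integrand is $F(y+\Sigma h+z)$ times a cylinder function of $(h,z)$. The lemma follows from \eqref{box}.
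\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Let $\chi:\R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[-1,2^{c_k}+2]$, and supported in $[-2,2^{c_k}+3]$. Multiply each $f_j$ by $\chi(x/P^{c_k})$ and extend it with period $X$. This does not change \eqref{hyp}. Rescale the functions and $\vartheta$ to $\T$. Let $f_0$ be the conjugate of the inner average in \eqref{hyp}, which is admissible, and define $F$ by \eqref{dual}. Then $\int f_kF=\int|f_0|^2$ is large, and hence so is $\|F\|_4$.

Fix $l\ge4$ with $l\tau>c_k$. Then $\|F\|_{H_l,H_l}^4=\|F\|_4^4+O(P^{c_k-l\tau})$ is large. A bounded number of applications of Lemma \ref{grow} replaces all the intervals in this norm by copies of $H_3=[0,1]$. Then Lemma \ref{lower} shows that $\|F\|_{U^2(\T)}$ is large. So $\widehat F(\zeta)$ is large for some $\zeta$, and necessarily $|\zeta|\le P^{c_k+o(1)}$. But
\[
\widehat F(\zeta)=\int e(\zeta u)\,d\vartheta(u)\cdot\int_\T e(-\zeta x)\,\E_n\,w(n)e(-\zeta\gamma_k(n))\prod_{0\le j<k}f_j(x+\gamma_j(n))\,dx ,
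\]
so both factors are large. Put $\xi_k=-\zeta/C_0$. In the original units the first factor is $\widehat\vartheta(\xi_kP^{-c_k})$. The induction hypothesis, applied to the second factor, provides $\xi_1,\dots,\xi_{k-1}$.
\end{proof}

We now take $w$ to be supported on the primes.

\begin{Corollary}\label{smooth}
Let $\eta>0$ and $S_jf(x)=\E_{|u|\le P^{c_j-\eta}}f(x+u)$. There is $\kappa>0$ such that for $P\ge2$, all intervals $I\subset(P,2P]$ and all $1$-bounded, $1$-Lipschitz functions $f_1,\dots,f_k$ on $\R$,
\[
\E_{x\in[0,P^{c_k}]}\Bigl|\frac1P\sum_{p\in I}\log p\,\Bigl(\prod_{j=1}^kf_j(x+p^{c_j})-\prod_{j=1}^kS_jf_j(x+p^{c_j})\Bigr)\Bigr|\ll P^{-\kappa}.
\]
\end{Corollary}

\begin{proof}
We first show that replacing only $f_k$ by $S_kf_k$ costs $O(P^{-\kappa})$ for some $\kappa=\kappa(\eta)>0$. If not, \eqref{hyp} is large along some sequence of $P$. Here $w(n)=\log n/\log(2P)$ on the primes of $I$ and $w=0$ elsewhere, and $2\vartheta$ is the unit mass at $0$ minus the uniform probability measure on $[-P^{c_k-\eta},P^{c_k-\eta}]$. Since $\widehat\vartheta(\xi_kP^{-c_k})\ll|\xi_k|P^{-\eta}$, the vector $\xi$ of Theorem \ref{inv} has $|\xi|\ge P^{\eta-o(1)}$. This contradicts Theorem \ref{primes}.

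That settles $k=1$. Let $k\ge2$, and let $\kappa'$ be the exponent for $c_1,\dots,c_{k-1}$. It remains to estimate the same average with
\[
\Bigl(\prod_{1\le j<k}f_j(x+p^{c_j})-\prod_{1\le j<k}S_jf_j(x+p^{c_j})\Bigr)S_kf_k(x+p^{c_k})
\]
in place of the bracket. Apply the first step to both terms, with $\kappa'/2$ in place of $\eta$. This replaces $S_kf_k$ by a $1$-bounded function $g$ with
\[
|g(x+(n+1)^{c_k})-g(x+n^{c_k})|\ll P^{\kappa'/2-1}\qquad(P<n\le2P).
\]
Partial summation and the case $k-1$ then give the bound $O(P^{-\kappa'/2})$.
\end{proof}

\section{Entropy and the choice of scale}

From now on $\eta=\frac14\min(1,c_1-c_0,\dots,c_k-c_{k-1})$. For $E\subset\Z$ put $\widetilde E=E+[0,1)$, and let $D_j(y)$ be the density of $\widetilde E$ in the interval of length $P^{c_j-\eta}$ centred at $y$.

\begin{Theorem}\label{scale}
There is $\epsilon>0$ such that the following holds for all sufficiently large integers $L$. Let $E\subset\{0,\dots,2^L-1\}$ have density $\delta\ge2^{-\epsilon L}$. Then for at least half of the integers $\nu\in[L/(4c_k),L/(2c_k)]$, the scale $P=2^\nu$ satisfies
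\[
\int_{\widetilde E}\int_1^2\prod_{j=1}^kD_j\bigl(x+(Pt)^{c_j}\bigr)\,dt\,dx\gg\delta^{k+1}2^L .
\]
\end{Theorem}

Let $\mu$ be normalized Lebesgue measure on $\widetilde E$. For $0\le r\le L$, let $d_r(x)$ be the density of $\widetilde E$ in the dyadic interval of length $2^r$ that contains $x$. Given $\sigma>0$, put
\[
R_r=\{x\in\widetilde E:\ d_{r-m}(x)\le e^{\sigma m}d_r(x)\text{ for all }0\le m\le r\}.
\]

\begin{Lemma}\label{entropy}
If $\delta\ge2^{-\epsilon L}$, then $\sum_{r=0}^L\mu(\widetilde E\setminus R_r)\ll\sigma^{-1}\sqrt\epsilon\,L$, with an absolute constant.
\end{Lemma}

\begin{proof}
On a dyadic interval of length $2^r$ that meets $\widetilde E$, the ratio $d_{r-1}/d_r$ takes values $1\pm a_r$ on the two halves, with $0\le a_r\le1$. The halves have conditional $\mu$-measures $(1\pm a_r)/2$. Since $(1+a)\log(1+a)+(1-a)\log(1-a)\ge a^2$, we get
\[
\frac12\sum_{r=1}^L\int a_r^2\,d\mu\le\sum_{r=1}^L\int\log\frac{d_{r-1}}{d_r}\,d\mu=\log\frac1\delta\le\epsilon L .
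\]
Hence $\int\sum_ra_r\,d\mu\le\sqrt{2\epsilon}\,L$. If $x\in\widetilde E\setminus R_r$, then $\sum_{r-m<i\le r}a_i(x)>\sigma m$ for some $m\ge1$. By the Hardy--Littlewood maximal inequality on $\Z$, the number of such $r$ is $O(\sigma^{-1}\sum_ia_i(x))$. Integrate over $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scale}]
Fix an integer $b$ with $2^b\ge100k$, and put $B=\lceil c_k\rceil+b$. For $\nu$ in the given range let
\[
r_j=\lceil c_j\nu\rceil+B,\qquad \rho_j=2^{-r_j}P^{c_j}\in[2^{-B-1},2^{-B}],\qquad m_0=\lceil\eta\nu\rceil+B+2 .
\]
Put $r_0=0$. For large $L$ we have $r_k\le L$ and
\begin{equation}\label{disjoint}
r_j-2m_0\ge r_{j-1}\qquad(1\le j\le k).
\end{equation}
Also $P^{c_j-\eta}\ll2^{r_j-m_0}\le\frac12P^{c_j-\eta}$, so $D_j\gg d_{r_j-m_0}$ pointwise. Let $\gamma$ be given by Theorem \ref{tri} with $\rho_0=2^{-B-1}$. We shall choose $\sigma\le\gamma/(10k)$ later, and implied constants will not depend on it.

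Let $I$ be a dyadic interval of length $2^r$ in which $\widetilde E$ has density $d(I)>0$. Define
\[
g_I(u)=d(I)^{-1}1_{R_r}(\inf I+2^ru)\qquad(0\le u<1),
\]
and $g_I(u)=0$ for other $u$. If $d(I)=0$, put $g_I=0$. Let $g_{I,m}$ be obtained by averaging $g_I$ over dyadic intervals of length $2^{-m}$. By the definition of $R_r$, for $0\le m\le r$,
\begin{equation}\label{frost}
0\le g_{I,m}\le e^{\sigma m},\qquad d(I)\,g_{I,m}(u)\le d_{r-m}(\inf I+2^ru).
\end{equation}
For a list $\mathbf I=(I_1,\dots,I_k)$ of dyadic intervals with $|I_j|=2^{r_j}$, and for $z\in[0,1)^k$, put
\[
Y_m(\mathbf I,z)=\int_1^2\prod_{j=1}^kg_{I_j,m}(z_j+\rho_jt^{c_j})\,dt .
\]
For $x\in\widetilde E$, let $I_j(x)$ be the dyadic interval of length $2^{r_j}$ containing $x$, and let $x_j\in[0,1)$ be the relative position of $x$ in it. Write $Y_m(x)$ for the value of $Y_m$ at these intervals and positions. By \eqref{frost},
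\begin{equation}\label{reduce}
\int_1^2\prod_{j=1}^kD_j\bigl(x+(Pt)^{c_j}\bigr)\,dt\gg Y_{m_0}(x)\prod_{j=1}^kd_{r_j}(x).
\end{equation}

Put $R=\bigcap_{j=1}^kR_{r_j}$. We claim that
\begin{equation}\label{incr}
\int_R|Y_m-Y_{m-1}|\,d\mu\ll2^{-\gamma m/2}\qquad(1\le m\le m_0).
\end{equation}
By \eqref{disjoint}, each $x$ lies in a unique chain of dyadic intervals
\[
[0,2^L)=J_{k+1}\supset I_k\supset J_k\supset\dots\supset I_1\supset J_1,\qquad |I_j|=2^{r_j},\quad|J_j|=2^{r_j-2m}.
\]
We compare this chain with a random one. For each $1\le j\le k$ and each possible $J_{j+1}$, choose independently a dyadic interval $\iota_j(J_{j+1})\subset J_{j+1}$ of length $2^{r_j}$, with probability proportional to its $\mu$-measure. (If $\mu(J_{j+1})=0$, choose arbitrarily.) Independently, let $z$ be uniform in $[0,1)^k$. For $j=k,\dots,1$ in turn, put $I_j=\iota_j(J_{j+1})$, and let $J_j\subset I_j$ contain the point with relative position $z_j$.

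A given chain with $\mu(J_1)>0$ occurs with probability
\[
\prod_{j=1}^k\frac{\mu(I_j)}{\mu(J_{j+1})}\,2^{-2m},\qquad\text{whereas}\qquad
\mu(J_1)=\prod_{j=1}^k\frac{\mu(I_j)}{\mu(J_{j+1})}\,\frac{\mu(J_j)}{\mu(I_j)} .
\]
If $J_1$ meets $R$, then $\mu(J_j)/\mu(I_j)\le2^{-2m}e^{2\sigma m}$ for every $j$. In that case $\mu(J_1)$ is at most $e^{2k\sigma m}$ times the probability of the chain.

If the random chain is the chain of $x$, then $|z_j-x_j|\le2^{-2m}$ for every $j$. The functions $g_{I,m}$ and $g_{I,m-1}$ have total variation $O(2^me^{\sigma m})$. So replacing $(x_j)$ by $(z_j)$ changes $Y_m$ and $Y_{m-1}$ by $O(2^{-m}e^{k\sigma m})$. Summing over the chains, we obtain
\[
\int_R|Y_m-Y_{m-1}|\,d\mu\ll2^{-m}e^{k\sigma m}+e^{2k\sigma m}\,\E_\iota\int_{[0,1)^k}|Y_m(\mathbf I,z)-Y_{m-1}(\mathbf I,z)|\,dz .
\]
Once the choices $\iota$ are fixed, $I_j$ depends only on $z_{j+1},\dots,z_k$. Write $Y_m-Y_{m-1}$ as a telescoping sum of $k$ terms. Each term has one factor $g_{I_j,m}-g_{I_j,m-1}$, whose integral over every dyadic interval of length $2^{1-m}$ is zero. By \eqref{frost} and Theorem \ref{tri}, the last integral is $O(e^{k\sigma m}2^{-\gamma m})$. Since $e^{3k\sigma}\le2^{\gamma/2}$, this proves \eqref{incr}.

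We now choose the constants. Fix $m_1$ so that the bounds \eqref{incr} for $m>m_1$ have sum at most $1/100$. Let $\theta\in(0,1)$ be small in terms of $c_1,\dots,c_k$. Choose $\sigma$ so that $e^{\sigma m_1}\le1+\theta$ and $e^{\sigma b}\le2$. Each map $\nu\mapsto r_j$ is $O(1)$-to-one. So by Lemma \ref{entropy}, if $\epsilon$ is small enough, at least half of the $\nu$ satisfy
\begin{equation}\label{good}
\sum_{j=1}^k\mu(\widetilde E\setminus R_{r_j})\le\theta/100 .
\end{equation}
Fix such a $\nu$. For large $L$ we have $m_0\ge m_1$. We discard the following points $x$.
\begin{enumerate}[(i)]
\item Those outside $R$. They have measure at most $1/100$.
\item Those with $\int_0^1g_{I_j(x)}<1-\theta$ for some $j$. The $\mu$-mean of $1-\int_0^1g_{I_j(x)}\ge0$ is $\mu(\widetilde E\setminus R_{r_j})$. By \eqref{good}, these points have measure at most $1/100$.
\item Those in $R$ with $x_j\ge1-2^{-b}$ for some $j$. By \eqref{frost}, they have measure at most $k2^{-b}e^{\sigma b}\le2/100$.
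\item Those with $d_{r_j}(x)<\delta/(100k)$ for some $j$. They have measure at most $1/100$.
\item Those in $R$ with $|Y_{m_0}(x)-Y_{m_1}(x)|>1/4$. By the choice of $m_1$, they have measure at most $4/100$.
\end{enumerate}
Let $x$ be one of the remaining points. Then $x_j+\rho_jt^{c_j}\in[0,1)$ for $1\le t\le2$. The function $g=g_{I_j(x),m_1}$ is at most $1+\theta$ and has integral at least $1-\theta$, so $\int_0^1(1-g)_+\le2\theta$. For non-negative numbers one has $\prod_jy_j\ge1-\sum_j(1-y_j)_+$. Hence $Y_{m_1}(x)\ge1-O(\theta)\ge3/4$, and $Y_{m_0}(x)\ge1/2$.

Thus the right side of \eqref{reduce} is $\gg\delta^k$ on a set of $\mu$-measure at least $1/2$. Since $|\widetilde E|=\delta2^L$, the theorem follows.
\end{proof}

\section{Application to multiple recurrence}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $L$ with $N<2^L\le2N$. If $\epsilon$ is small and $N$ is large, Theorem \ref{scale} applies to $E$. Let $P=2^\nu$ be one of the $\gg\log N$ scales that it provides. Put
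\[
f_0(x)=\sum_{a\in E}\max\bigl(0,\min(x-a,\,a+\tfrac13-x)\bigr),\qquad f(x)=f_0(x-\tfrac13).
\]
These functions are $1$-bounded and $1$-Lipschitz. If $f_0(x)f(x+p^{c_j})>0$, then $x\in a+(0,\frac13)$ and $x+p^{c_j}\in a'+(\frac13,\frac23)$ for some $a,a'\in E$. Hence $a'=a+[p^{c_j}]$. Writing $r(p)=|E\cap\bigcap_j(E-[p^{c_j}])|$, we obtain
\[
r(p)\ge\int_\R f_0(x)\prod_{j=1}^kf(x+p^{c_j})\,dx .
\]
Cover $[0,2^L]$ by intervals of length $P^{c_k}$ and apply Corollary \ref{smooth} on each. This gives
\[
\frac1P\sum_{P<p\le2P}r(p)\log p\ge\int_\R f_0(x)\,\frac1P\sum_{P<p\le2P}\log p\prod_{j=1}^kS_jf(x+p^{c_j})\,dx-O(NP^{-\kappa}).
\]
All terms in the integral are non-negative, and $S_jf(y)\gg D_j(y')$ whenever $|y-y'|\le\frac14P^{c_j-\eta}$. Split $(P,2P]$ into intervals $J$ of length $\asymp P^{2/3}$. By Ingham's theorem \cite{In}, $\sum_{p\in J}\log p\gg|J|$ for each of them. If $p$ and $Pt$ lie in the same $J$ and $|x-x'|\le1$, then
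\[
|x+p^{c_j}-x'-(Pt)^{c_j}|\ll1+P^{c_j-1/3}=o(P^{c_j-\eta}).
\]
So the integral is
\[
\gg\int_{\widetilde E}\int_1^2\prod_{j=1}^kD_j\bigl(x'+(Pt)^{c_j}\bigr)\,dt\,dx'\gg\delta^{k+1}N .
\]
Since $P\ge N^{1/(4c_k)}$, this dominates the error $O(NP^{-\kappa})$ if $(k+1)\epsilon<\kappa/(4c_k)$. Therefore $\sum_{P<p\le2P}r(p)(\log p)/p\gg\delta^{k+1}N$. The intervals $(P,2P]$ are disjoint and lie in $(N^{1/(4c_k)},N^{1/c_k}]$. Summing over them proves the inequality. For large $N$ and $p$ in this range, the numbers $0,[p^{c_1}],\dots,[p^{c_k}]$ are distinct.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rec}]
Let $\delta=\mu(A)$, and let $N$ be the least integer with $N\ge N_0$ and $N^{-\epsilon}\le\delta/2$. For $x\in X$, let $\delta(x)$ be the density of $E_x=\{1\le n\le N:T^nx\in A\}$. By Jensen's inequality,
\[
\int_{\{\delta(x)\ge\delta/2\}}\delta(x)^{k+1}\,d\mu\ge\delta^{k+1}-(\delta/2)^{k+1}\ge\delta^{k+1}/2 .
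\]
Apply Theorem \ref{main} to $E_x$ for these $x$, and integrate. Since $T$ preserves $\mu$, we get
\[
\sum_{p\le N^{1/c_k}}\frac{\log p}{p}\,\mu\bigl(A\cap T^{-[p^{c_1}]}A\cap\dots\cap T^{-[p^{c_k}]}A\bigr)\gg\delta^{k+1}\log N .
\]
The weights have sum $O(\log N)$, and $N\ll\delta^{-1/\epsilon}$. The corollary follows.
\end{proof}

\end{document}
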